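\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,latexsym}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calW}{{\mathcal W}}
\newcommand{\pf}{\noindent {\it Proof:} }
\newcommand{\done}{\hfill $\Box$\bigskip}

\begin{document}

\title[Finite Covers with Free Derivation Modules]
{On Finite Covers of Surface Singularities with Free Derivation Modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

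\begin{abstract}
The Zariski--Lipman conjecture predicted that, in characteristic zero, a
local algebra $A$ is regular whenever its lowest Andr\'e-Quillen cohomology
module $\Der(A)$ is free. A counterexample was recently announced in
\cite{OAI}. We prove that counterexamples are cofinal among all surface
singularities: every two-dimensional complete local domain with coefficient
field $\C$ has a module-finite extension which is normal, is not regular,
and has a free module of derivations. The proof does not use \cite{OAI}.
\end{abstract}

\maketitle

\section*{Overview}

One expects the Andr\'e-Quillen (co)homology of a commutative ring to be
small only when the singularities of the ring are mild. In high degrees this
is the subject of two conjectures of Quillen. The one on maps of finite flat
dimension is a theorem of Avramov \cite{Avr}. Turner \cite{Tur} proved the
other for Cohen-Macaulay sources of characteristic 2, and his approach has
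now been completed in all positive characteristics; see Sch\"urg \cite{Sch},
who also credits work of Liu. This paper concerns characteristic zero and the
other end of the theory, the module $D^{0}(A|\C;A)=\Der(A)$ of $\C$-linear
derivations. Here the expectation took the following form.

\bigskip

\noindent {\bf Zariski--Lipman Conjecture:} (see \cite{Lip}) {\it If $A$ is a
local ring of a complex variety and $\Der(A)$ is free, then $A$ is regular.}

\bigskip

Lipman showed that such an $A$ is normal. The conjecture holds for graded
rings \cite{Hoc}, for singular loci of codimension at least three
\cite{Fle2}, for complete intersections \cite{Kal}, for log canonical
singularities \cite{Dru}, for surface singularities of small genus \cite{BG},
and under conditions on the associated foliations \cite{Cor}. However, a
preprint of OpenAI \cite{OAI} announces a singular normal surface with free
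tangent sheaf. This raises the question of how much freeness of $\Der(A)$
does restrict a surface singularity. We show that, up to finite covers, it
imposes no restriction at all.

\bigskip

\noindent {\bf Main Theorem:} {\it Let $B$ be a two-dimensional complete
Noetherian local domain with coefficient field $\C$. There is a module-finite
extension $B\subseteq A$ such that $A$ is a normal Gorenstein local domain,
$A$ is not regular, and $\Der(A)\cong A^{2}$.}

\bigskip

\noindent {\bf Corollary.} {\it
\begin{enumerate}
\item Every normal complex surface germ is the image, under a finite
holomorphic map, of a singular normal algebraic surface germ with free
tangent sheaf.
\item The absolute integral closure of $B$ is a directed union of singular
normal finite $B$-algebras whose derivation modules are free and whose rings
of differential operators are generated by functions and derivations.
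\item Given finitely many smooth projective curves of positive genus, there
is a counterexample to the Zariski--Lipman Conjecture whose resolution has
distinct exceptional curves mapping onto them.
\end{enumerate}}

\bigskip

The existence of one counterexample is due to \cite{OAI}, and by
\cite{Bec,Reg} it already refutes Nakai's conjecture on differential
operators. What is new here is that $B$ is arbitrary. We have compared our
result with the statement of \cite{OAI} only, and make no claim about the
relation between the proofs. We do not settle the Herzog--Vasconcelos
question of whether a derivation module of finite projective dimension must
be free.

The proof starts from the fibre product of $B$ with a cone over a curve of
very large degree. We cut this surface into two charts and reglue them by a
Hamiltonian flow. The Hamiltonian is chosen from the Koszul class $1/FG$ of
two functions, so that the tangent bundle becomes trivial to leading order.
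A linear obstruction remains. In the first section we analyse the equation
adjoint to it. In the second we arrange that the curves $F=0$ and $G=0$ have
pairs of branches with very high contact. These supply free linear
parameters, enough to remove the obstruction. The third section carries out
the regluing. Positive weight deformations of cones go back to Pinkham
\cite{Pin}, and the use of $1/FG$ is Serre's construction of rank two
bundles. The Baum--Bott residue \cite{BB} is what led us to take $F$ and $G$
inhomogeneous.

\section{The adjoint equation}

In this section we prepare the ring $B$ and study a differential equation
over it. The outcome is Proposition \ref{finite}.

For a $\Z$-graded ring or module $M$, let $\widehat M$ consist of the series
$\sum_{j\geq j_{0}}m_{j}$ with $m_{j}\in M_{j}$. The {\it weight} of a series
is the least $j$ that occurs. It has {\it class} $c$ if every $j$ that occurs
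is congruent to $c$ modulo 3. The Euler derivation is denoted $\xi$, and
$L$ denotes Lie derivative. Differential forms over complete rings are always
continuous.

\subsection{Preparation of the base}

\begin{lemma}\label{prep}
After replacing $B$ by a finite extension, we may assume that $B$ is a normal
Gorenstein local domain, finite over $P=\C[[x_{1},x_{2}]]$, and that no
component of the branch curve of $P\subseteq B$ is a line.
\end{lemma}

\pf First normalize. If the canonical module $K$ is not free, use the
standard double cover $B\oplus K$ defined by a section of $K^{[-2]}$ with
reduced divisor. Such a section exists by the local Bertini theorem
\cite{Fle1}. The cover is normal, local, and isomorphic to its own canonical
module. Now choose parameters such that no branch of the branch curve is
tangent to $x_{1}=0$, and replace $x_{2}$ by $x_{2}+cx_{1}^{2}$ for a general
constant $c$. \done

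Let $m$ be the rank of the free $P$-module $B$, and give $x_{1},x_{2}$ the
weight $e=3\cdot m!$. Put $\Omega_{B}=\Hom_{B}(\Der(B),B)$; this is the module
of 1-forms on the punctured spectrum. Choose a generator $\omega_{B}$ of the
2-forms there, and set
$$
dx_{1}\wedge dx_{2}=u\,\omega_{B},\qquad v=u\xi,\qquad
I=\{\gamma(v)\,|\,\gamma\in\Omega_{B}\}.
$$
The element $u$ generates the different, so $b\mapsto\Tr(b/u)$ generates
$\Hom_{P}(B,P)$. Let $\Delta\in P$ be the discriminant, $\Delta_{0}$ its
initial form, and $P^{\circ}=\C[x_{1},x_{2}][1/(x_{1}\Delta_{0})]$.

\begin{lemma}\label{vfield}
\begin{enumerate}
\item $v\in\Der(B)$, and the ideal $I$ contains powers of $x_{1}$ and $x_{2}$.
\item Let $\zeta$ lie in $B[1/u]$ or in $\Omega_{B}[1/u]$, and let $b\in B$.
If $(L_{v}+b)\zeta$ has no poles, then neither does $\zeta$.
\item $B\otimes_{P}\widehat{P^{\circ}}\cong\widehat\Lambda$ for a finite
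\'etale graded $P^{\circ}$-algebra $\Lambda$ with weights in $3\Z$.
\end{enumerate}
\end{lemma}

\pf We have $i_{v}\omega_{B}=e(x_{1}dx_{2}-x_{2}dx_{1})$. This form is regular,
and it is nonzero wherever the punctured spectrum is \'etale over $P$. It
restricts to a nonzero form on each component of $u=0$, since no component
maps to a line. So $v$ is regular, vanishes nowhere on the punctured spectrum,
and is transverse to those components. This gives (1). It also shows that
$L_{v}$ raises a positive pole order along such a component by one, which
gives (2).

The algebra in (3) is finite \'etale over
$\widehat{P^{\circ}}=P^{\circ}_{0}((x_{1}))$. Adjoin $x_{1}^{1/m!}$. By
Abhyankar's lemma and purity \cite[X, XIII]{SGA}, the algebra then extends to
a finite \'etale algebra over $P^{\circ}_{0}[[x_{1}^{1/m!}]]$. By completeness
it is induced from $P^{\circ}_{0}$, compatibly with the Galois action. Now
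take invariants. \done

We put $\tau_{1}=dx_{1}/(eux_{1})$, so that $\tau_{1}(v)=1$.

\subsection{The equation and its degenerate solutions}

Several operations below lower weights by an amount that is bounded in terms
of $B$ alone. Fix an integer $n\equiv1\pmod 3$ which is large compared with
all of these bounds. Let $\calS=\{n,n+3,\ldots,n+12\}$. Introduce ten variables
$X^{j}_{r}$ of weight $r$, for $j=1,2$ and $r\in\calS$, so that
$v(X^{j}_{r})=ruX^{j}_{r}$. Put
$$
F=\sum_{r}X^{1}_{r},\qquad G=\sum_{r}X^{2}_{r},\qquad s=(F,G),\qquad
\beta=\xi(F)\,dG-\xi(G)\,dF.
$$
A dot denotes the standard pairing of two-component vectors. The word {\it
degree} refers to the degree in the variables $X$.

Let $\calW$ be the space of pairs $(y,\gamma)$, where $y\in B[[X]]^{2}$ has
degrees $\equiv1$ and $\gamma\in\Omega_{B}[[X]]$ has degrees $\equiv2\pmod3$.
Call $a\in\C$ {\it admissible} if $a\notin\Z\setminus3\Z$.

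\begin{lemma}\label{solve}
Let $a$ be admissible and $(y,\gamma)\in\calW$. Over
$\widehat{\Lambda[X]}$ there are a unique function $f$ and a unique 1-form
$\Xi$, both of class 2, such that
\begin{equation}\label{adj}
(L_{v}-au)\Xi+y\cdot ds+\gamma=df,\qquad \Xi(v)=y\cdot s.
\end{equation}
The loss of weight in solving is bounded in terms of $B$, and each
homogeneous component of $\Xi$ is a rational function of $a$.
\end{lemma}

\pf Contraction with $v$ gives
\begin{equation}\label{feq}
u\xi(f)=(v-au)(y\cdot s)+y\cdot v(s)+\gamma(v).
\end{equation}
This determines $f$, because weight 0 does not occur. Write
$\Xi=(y\cdot s)\tau_{1}+\Xi'$ with $\Xi'(v)=0$. On forms that vanish on $v$ we
have $L_{v}-au=u(L_{\xi}-a)$. This is invertible term by term, because weight
$a$ does not occur. \done

Call a pair $(\Xi,y)$ {\it elementary} if
$$
\Xi=s\cdot\Upsilon+c\beta,\qquad y=\Upsilon(v),
$$
where $c\in B$ satisfies $uc\in I$, and both components of $\Upsilon$ lie in
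$\sum B\,dX^{j}_{r}+\sum\Omega_{B}X^{j}_{r}$. This notion does not involve $a$.

\begin{proposition}\label{degenerate}
In Lemma \ref{solve}, suppose that $y$ has degree 1, that $\gamma$ has
degree 2, and that $\Xi$ restricts to zero on the locus $F=G=0$. Then
$(\Xi,y)$ is elementary.
\end{proposition}

Call a function on $\calS\times\calS$ {\it additive} if it has the form
$p_{r}+q_{r'}$. Throughout this subsection $w=r+r'$. We need the following

\begin{lemma}\label{additive}
Let $D(w)$ be a polynomial of degree $k\leq2$ whose coefficients are
endomorphisms of a vector space, with invertible leading coefficient $U$. If
$z_{rr'}$ is additive and $D(w)z_{rr'}=0$ on $\calS\times\calS$, then $z=0$.
\end{lemma}

\pf Take the $k$th divided difference in $r'$ of
$D(r+r')p_{r}=-D(r+r')q_{r'}$. It shows that $Up_{r}$, and hence $p_{r}$, is
a polynomial in $r$ of degree at most $k$. The same holds for $q$. Then
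$D(r+r')z_{rr'}$ has degree at most 4 in each variable and vanishes on a
$5\times5$ grid, so it vanishes identically. Comparing top degree terms gives
$z=0$. \done

\noindent {\it Proof of Proposition \ref{degenerate}:} Write
$$
\Xi=\sum\Xi^{jk}_{rr'}X^{j}_{r}\,dX^{k}_{r'}
+\tfrac12\sum\zeta^{jk}_{rr'}X^{j}_{r}X^{k}_{r'},\qquad
y_{k}=\sum y^{jk}_{r}X^{j}_{r}.
$$
Here the $\zeta^{jk}_{rr'}=\zeta^{kj}_{r'r}$ are 1-forms over
$\widehat\Lambda$. Expand $f$ and $\gamma$ in the same symmetric way. Put
$\nabla_{w}=L_{v}+(w-a)u$ and
$\Theta^{jk}_{rr'}=r'\Xi^{jk}_{rr'}+r\Xi^{kj}_{r'r}$. Then (\ref{adj}) and
(\ref{feq}) give
\begin{gather}
\nabla_{w}\Xi^{jk}_{rr'}+y^{jk}_{r}=f^{jk}_{rr'},\qquad
(v+wu)f^{jk}_{rr'}\in B,\label{e1}\\
\nabla_{w}\zeta^{jk}_{rr'}+\Theta^{jk}_{rr'}\,du+\gamma^{jk}_{rr'}
=df^{jk}_{rr'},\label{e2}\\
u\Theta^{jk}_{rr'}+\zeta^{jk}_{rr'}(v)=y^{jk}_{r}+y^{kj}_{r'}.\label{e3}
\end{gather}
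The hypothesis says precisely that every $\Xi^{jk}$ and every $\zeta^{jk}$ is
additive.

We first show that all the coefficients are defined over $B$. By (\ref{e1}),
the operator $(v+wu)\nabla_{w}$ kills $\Xi^{jk}_{rr'}$ in
$\widehat\Lambda/B[1/u]$. Its leading coefficient in $w$ is $u^{2}$. So
Lemma \ref{additive} puts $\Xi^{jk}_{rr'}$, and then $f^{jk}_{rr'}$, in
$B[1/u]$. The same lemma, applied to (\ref{e2}), puts $\zeta^{jk}_{rr'}$ in
$\Omega_{B}[1/u]$. Lemma \ref{vfield}(2) now removes the poles of
$f^{jk}_{rr'}$, $\Xi^{jk}_{rr'}$ and $\zeta^{jk}_{rr'}$, in that order.

Next write $\Xi^{jk}_{rr'}=p^{jk}_{r}+q^{jk}_{r'}$ over $B$. By (\ref{e3}),
the function $r'p^{jk}_{r}+rp^{kj}_{r'}$ is additive. Taking mixed differences
shows that $p^{jk}$ and $p^{kj}$ are affine with opposite slopes. After moving
constants into $q$, we have $p^{11}=p^{22}=0$ and
$p^{12}_{r}=-p^{21}_{r}=cr$ with $c\in B$. Since the $\zeta^{jk}$ are additive,
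it follows that
$$
\Xi=s\cdot\Upsilon+c\beta,\qquad
\Upsilon_{j}\equiv\sum q^{jk}_{r}\,dX^{k}_{r}\pmod{\Omega_{B}[X]}.
$$
Now $\beta(v)=0$, so $s\cdot(y-\Upsilon(v))=0$. Therefore
$y=\Upsilon(v)+\varphi\,(G,-F)$ for some $\varphi\in B$.

Finally, work modulo $I$, which contains $v(B)$. We have
$$
y^{21}_{r}\equiv ruq^{12}_{r}+\varphi,\qquad
y^{12}_{r}\equiv ruq^{21}_{r}-\varphi.
$$
Put $\rho=r-a$ and $\rho'=r'-a$; both are nonzero. By (\ref{e1}), the symmetry
$f^{12}_{rr'}=f^{21}_{r'r}$ becomes
$$
(\rho+\rho'+a)(\rho+\rho'+2a)\,uc+\rho\,uq^{12}_{r'}-\rho'\,uq^{21}_{r}
\equiv2\varphi.
$$
Dividing by $\rho\rho'$, we see that
$$
\Big(\frac{\rho}{\rho'}+\frac{\rho'}{\rho}\Big)uc
+\frac{2a^{2}uc-2\varphi}{\rho\rho'}
$$
is additive modulo $I$. The functions $1,\rho,1/\rho$ are linearly independent
on $\calS$. Hence $uc\in I$ and $\varphi\in I$. Write $\varphi=\gamma'(v)$ with
$\gamma'\in\Omega_{B}$, and replace $\Upsilon$ by $\Upsilon+(G,-F)\gamma'$.
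\done

\subsection{Reduction to finitely many tests}

Take polynomials $t,f_{1},\ldots,f_{4},g_{1},\ldots,g_{4}$ in
${\mathbb Q}[z]$ with $f_{1}(0)\neq0$ and $\Delta_{0}(1,t(0))\neq0$. Put
$f_{0}=-\sum_{k\geq1}z^{k}f_{k}$ and $g_{0}=-\sum_{k\geq1}z^{k}g_{k}$. The
associated {\it model} $\kappa$ is the substitution into $\C[[z]]((T))$ given by
$$
x_{1}=T^{e},\quad x_{2}=tT^{e},\quad
X^{1}_{n+3k}=f_{k}T^{n+3k},\quad X^{2}_{n+3k}=g_{k}T^{n+3k}.
$$
Under $\kappa$, the function $F$ becomes $T^{n}(T^{3}-z)$ times a unit of
$\C[[z,T]]$, and $G$ becomes divisible by $T^{3}-z$. For a 2-form $\eta$ over
$\widehat{\Lambda[X]}$, put
$$
\eta_{\kappa}=\frac{\kappa^{*}\eta}{dF\wedge dT/T}\bigg|_{z=T^{3}}
\in B\otimes_{P}\C((T)).
$$
Write $[\;\cdot\;]_{0}$ for the coefficient of $T^{0}$. A {\it test} is a
triple $(\kappa,b,i)$, where $b$ belongs to a fixed $P$-basis of $B$ and
$i\equiv2\pmod3$. It defines a linear functional on $\calW$, depending on $a$:
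$$
E(y,\gamma)=\big[\Tr\big(bT^{i}(\Xi\wedge\tau_{1})_{\kappa}\big)\big]_{0}.
$$
There are countably many tests. Call $(\Xi,y)$ {\it good} if it is the sum of
an elementary pair and a pair of weight $>3n$.

\begin{proposition}\label{finite}
There are tests $(\kappa_{l},b_{l},i_{l})$, $1\leq l\leq l_{0}$, with
functionals $E_{l}$, such that the following holds for all but finitely many
admissible $a$. If $(y,\gamma)\in\calW$ is killed by every $E_{l}$, then
$(\Xi,y)$ is good.
\end{proposition}

\pf Fix $a$, and suppose first that all tests kill $(y,\gamma)$. The trace form
is nondegenerate, and exponents $i\not\equiv2$ give zero for reasons of class.
So $(\Xi\wedge\tau_{1})_{\kappa}=0$ for all $\kappa$. Also $\Xi(v)=y\cdot s$
vanishes on the arc $z=T^{3}$. Hence $\Xi$ pulls back to zero on this arc, on
every sheet of $B$ over it.

On the locus $F=G=0$, use $T,t,f_{1},\ldots,f_{4},g_{1},\ldots,g_{4}$ as
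\'etale coordinates. The coefficients of the restriction of $\Xi$ are Laurent
series in $T$ whose terms are regular functions of the other nine coordinates.
Models with constant polynomials show that the coefficient of $dT$ vanishes.
Adding $z$ to one of the constants then shows that the lowest term of the
corresponding coefficient vanishes on a dense set. So $\Xi$ restricts to zero.
Its part of degree 2 is covered by Proposition \ref{degenerate}. The remaining
parts of $y$ and $\Xi$ have degree at least 4, and so weight $>3n$. Thus
$(\Xi,y)$ is good.

Goodness depends only on $(y,\gamma)$ modulo a fixed high weight, so it is the
vanishing of finitely many continuous functionals. Since $\calW$ is a product
of finite-dimensional spaces, each of these functionals is a finite linear
combination of tests. Hence finitely many tests suffice for each single $a$.

Enumerate the tests, and let $Y_{k}$ be the set of admissible $a$ for which
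the first $k$ tests do not suffice. Membership in $Y_{k}$ is a comparison of
ranks of finite matrices over $\C(a)$. So $Y_{k}$ is finite or cofinite in the
admissible numbers. We have shown that $\bigcap Y_{k}$ is empty. As $\C$ is
uncountable, some $Y_{k}$ is finite. \done

\section{An auxiliary cover on which the obstruction vanishes}

We now build the surface that will be reglued, giving it two special points
for each of the tests in Proposition \ref{finite}. We then define the
obstruction and remove it.

\subsection{A complete intersection with prescribed germs}

Choose $M$ so that $N=n+3M$ exceeds $10n+10\max|i_{l}|$. To
$x_{1},x_{2},X^{j}_{r}$ adjoin variables
\begin{enumerate}
\item $H_{l}$ of weight $2N+i_{l}$, for $1\leq l\leq l_{0}$;
\item $W_{0},W_{1}$ of weight $3N$, and $W_{2},\ldots,W_{k}$ of weight $3N+1$.
\end{enumerate}
Here $k\in\{2,3,4\}$ is chosen so that the sum of all the weights is divisible
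by 3. Let $Q$ be the resulting polynomial ring, in $\nu$ variables.

For each $l$ define two substitutions $\kappa_{l}^{+}$ and $\kappa_{l}^{-}$ on
$Q$. They agree with $\kappa_{l}$ on the old variables, except that
$$
X^{2}_{n}=(g_{0}\pm z^{M})T^{n}.
$$
Under $\kappa^{-}_{l}$ we put $H_{l}=T^{2N+i_{l}}$. In every other case the
variables $H$ are sent to zero. Finally, $W_{1}=T^{3N}$, $W_{j}=T^{3N+1}$ for
$j\geq2$, and $W_{0}=(z+c_{l}^{\pm})T^{3N}$ with distinct constants
$c^{\pm}_{l}$. Put
$$
q_{1}=x_{1}\Delta_{0}W_{1}W_{2},\qquad q_{2}=X^{1}_{n},\qquad T=W_{2}/W_{1}.
$$

\begin{lemma}\label{bertini}
For arbitrarily large $a\in3\Z$ there is a two-dimensional normal graded
quotient $R$ of $Q$, with $C=\Proj R$, having the following properties:
\begin{enumerate}
\item $R$ is Gorenstein, with generating 2-form $\omega_{R}$ of weight $-a$;
\item $x_{1},x_{2}$ and $q_{1},q_{2}$ are systems of parameters;
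\item there are points $o^{\pm}_{l}\in C$, with local parameter $z$, at which
the variables agree with $\kappa^{\pm}_{l}$ modulo $z^{2N}$;
\item the zeros of $q_{2}$ on $C$ are simple, and $X^{2}_{n}\neq0$ at those
other than the $o_{l}^{\pm}$.
\end{enumerate}
\end{lemma}

\pf Modulo $z^{2N}$, the substitutions define disjoint curvilinear subschemes
of the smooth open set $W_{1}W_{2}\neq0$ of $\Proj Q$. For $\delta$ large and
divisible, the ideal sheaf of their union is generated by forms of weight
$\delta$. Let $R$ be the quotient by $\nu-2$ general such forms.

At the prescribed points these forms have independent differentials, because
the subschemes are curvilinear. Elsewhere on the punctured affine space the
linear system has no base points. So Bertini's theorem gives transversality
there, both in the whole space and in the hyperplane $q_{2}=0$. By a dimension
count, the intersection there avoids the codimension two cones
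$x_{1}=x_{2}=0$ and $q_{2}=q_{1}X^{2}_{n}=0$. Thus $R$ is a complete
intersection with an isolated singularity, and $a$ is $(\nu-2)\delta$ minus
the sum of the weights. \done

We take $a$ outside the exceptional set of Proposition \ref{finite}, and very
large compared with $N$.

\subsection{Charts, weights and residues}

Let $q_{12}=q_{1}q_{2}$. For $i\in\{1,2,12\}$ put
$$
R_{i}=R[1/q_{i}],\qquad \calO=B\otimes_{P}\widehat R,\qquad
\calO_{i}=B\otimes_{P}\widehat{R_{i}}.
$$
The ring $\widehat R$ is ramified over $P$ only along lines, and $B$ is
ramified along no line. So the punctured spectrum of $\calO$ is regular, and
on it $v=u\xi$ and $\omega=\omega_{R}/u$ are regular and nowhere zero. The ring
$\calO_{i}$ arises from the finite type $\calO$-algebra
$\calO\otimes_{R}(R_{i})_{\geq0}$ by completing at $q_{i}$ and then inverting
$q_{i}$. By excellence, it is regular.

Put $\theta=i_{v}\omega=i_{\xi}\omega_{R}$. For every 1-form $\alpha$ we have
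\begin{equation}\label{theta}
\alpha\wedge\theta=\alpha(v)\,\omega,\qquad d\theta=-au\,\omega.
\end{equation}
Choose $\gamma_{j}\in\Omega_{B}$ with $\gamma_{j}(v)=x_{j}^{k}$, where $k\geq1$
depends only on $B$. Choose $\epsilon_{j}\in R_{2}$, homogeneous of weight
$-ke$, with $\epsilon_{1}x_{1}^{k}+\epsilon_{2}x_{2}^{k}=1$. Put
$\tau_{2}=\sum\epsilon_{j}\gamma_{j}$. Then $\tau_{i}(v)=1$, and
$\tau_{i},\theta$ is a basis of the 1-forms over $\calO_{i}$ for $i=1,2$.
Expanding in the basis $\tau_{1},\theta$ gives
\begin{equation}\label{taus}
\alpha\wedge\tau_{1}+\alpha(v)\,\tau_{1}\wedge\tau_{2}=\alpha\wedge\tau_{2}.
\end{equation}

On these rings we measure weights as follows. A function has weight $\geq j$
if it lies in $B\otimes_{P}(\widehat{R_{i}})_{\geq j}$. A 2-form $g\omega$ has
weight $\geq j$ if $g$ has weight $\geq j+a$. A 1-form has weight $\geq j$ if
it is a sum of terms $b\alpha$ and $g\gamma$, where $b\in B$ and
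$\gamma\in\Omega_{B}$, and where the form $\alpha$ and the function $g$ over
$\widehat{R_{i}}$ have weight $\geq j$. Elements of $B$ have class 0. By
Lemma \ref{vfield}(3), the rings $\calO_{1}$ and $\calO_{12}$ are also
completions of graded rings. The two notions of weight on them differ by an
amount bounded in terms of $B$.

\begin{lemma}\label{estimates}
Up to losses bounded in terms of $B$, the operators $d$ and $i_{v}$ preserve
weights, wedge products add weights, and $\tau_{1},\tau_{2}$ have weight
$\geq0$. With such a loss, the equation $(v+au)v(h)=g$ can be solved in
$\calO_{12}$ whenever $g$ has class 1 or has weight $>n$.
\end{lemma}

\pf The form $\sum\epsilon_{j}x_{j}^{k-1}dx_{j}/e$ over $R_{2}$, and the form
$dx_{1}/(ex_{1})$ over $R_{1}$, take the value 1 on $\xi$. Together with
$\theta$, each gives a homogeneous basis. So, with bounded loss, any 1-form is
a sum of terms $g\gamma$ and a multiple of $\theta$. Now
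$\gamma\wedge\theta=\gamma(v)\omega$, while $\gamma\wedge\gamma'$ and $d\gamma$
lie in $B\omega_{B}$. Moreover $\omega_{B}=J\omega$, where
$J=dx_{1}\wedge dx_{2}/\omega_{R}\in R$ has weight $a+2e$. The first assertion
follows. For the second, invert $u(\xi+a)u\xi$ term by term. The weights $0$
and $-a$ do not occur. \done

Let $\eta$ be a 2-form over $\widehat{R_{12}}$. Its component of weight zero is
$\eta_{0}\wedge dT/T$, with $\eta_{0}$ a rational 1-form on $C$. Define
$\Res\eta$ to be the sum of the residues of $\eta_{0}$ at the zeros of $q_{2}$.
For a form over $\calO_{12}$, take the trace first. Then $\Res$ kills exact
forms, forms of positive weight, and forms over $\calO_{1}$. By the residue
theorem it also kills forms over $\calO_{2}$.

A {\it coboundary} is a difference of an object over chart 1 and an object
over chart 2.

\begin{lemma}\label{duality}
\begin{enumerate}
\item Every function in $\calO_{12}$ of weight $>a$ is a coboundary. A
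coboundary of weight $\geq j$ is a difference of functions of weight $\geq j$.
\item $g\in\calO_{12}$ is a coboundary if $\Res(yg\omega)=0$ for all
$y\in B\otimes_{\C[x]}R$.
\item $\partial\in\Der(B)\otimes_{P}\widehat{R_{12}}$ is a coboundary if
$\Res(\gamma(\partial)\omega)=0$ for all
$\gamma\in\Omega_{B}\otimes_{\C[x]}R$.
\end{enumerate}
\end{lemma}

\pf By graded local duality \cite[\S3.6]{BH}, the module
$R_{12}/(R_{1}+R_{2})$ vanishes in weights $>a$ and is one-dimensional in
weight $a$. Multiplication pairs its weight $j$ part perfectly with $R_{a-j}$.
The functional $\Res$ detects the weight $a$ part, since
$\Res(dq_{2}/q_{2}\wedge dT/T)\neq0$. Now $B$ and $\Der(B)$ are free over $P$,
and $\Tr(\,\cdot\,/u)$ identifies their $P$-duals with $B$ and $\Omega_{B}$.
\done

Through each zero $o$ of $q_{2}$ passes one branch $z=z_{o}(T)$ of $F=0$. The
ring $\calO_{1}/(F)$ is the product of the rings $B\otimes_{P}\C((T))$ of these
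branches. For a 2-form $\eta$ over $\calO_{1}$, let $\eta_{o}$ be the
restriction of $\eta/(dF\wedge dT/T)$ to the branch. Expanding $1/(z-z_{o}(T))$
in powers of $T$ gives
\begin{equation}\label{local}
\Res(\eta/F)=\sum_{o}[\Tr\eta_{o}]_{0}.
\end{equation}

\subsection{The obstruction}

For $\lambda\in\C^{l_{0}}$ put
$$
G_{\lambda}=G+\sum\lambda_{l}b_{l}H_{l},\qquad s_{\lambda}=(F,G_{\lambda}).
$$
The leading term of $G_{\lambda}$ is $\pm T^{N}$ on the branch through
$o^{\pm}_{l}$. On every other branch it is a nonzero multiple of $T^{n}$. So
for $i=1,2$ there are vectors $w_{i}\in\calO_{i}^{2}$, of class 2 and weight
$\geq-N$, with
$$
G_{\lambda}w^{1}_{i}-Fw^{2}_{i}=1.
$$
We take $w_{2}=(0,-1/F)$. Put $\psi_{\lambda}=-w_{1}^{1}/F$. Then
$w_{2}-w_{1}=\psi_{\lambda}s_{\lambda}$.

Let $h$ be the solution of class 1 of $(v+au)v(h)=\psi_{\lambda}$. Define a
vector field $Z$ and a 1-form $\mu$ over $\calO_{12}$ by
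$$
i_{Z}\omega=dh,\qquad \mu=au\,dh+d(v(h)).
$$
We have $\alpha(Z)\omega=\alpha\wedge dh$ for all $\alpha$. So (\ref{theta})
and Cartan's formula give
\begin{equation}\label{lie}
L_{Z}\omega=0,\qquad L_{Z}\theta=-\mu,\qquad \mu(v)=\psi_{\lambda}.
\end{equation}
Hence there is a vector $\chi\in\calO_{12}^{2}$ with
\begin{equation}\label{chi}
L_{Z}(s_{\lambda}\theta)=w_{1}\tau_{1}-w_{2}\tau_{2}+\chi\theta.
\end{equation}

\begin{theorem}\label{vanishing}
For some $\lambda$, the components of $\chi$ and the restriction $Z|_{B}$ are
coboundaries.
\end{theorem}

For a 1-form $\Xi$ over $\widehat{\Lambda[X]}$ and for $y\in B[[X]]^{2}$, put
$$
\Phi_{\lambda}(\Xi,y)=\Res\big(\psi_{\lambda}\,\Xi\wedge\tau_{1}
+(y\cdot w_{2})\,\tau_{1}\wedge\tau_{2}\big).
$$
By (\ref{local}), with $\eta=\Xi\wedge\tau_{1}$, the first term equals
\begin{equation}\label{branches}
-\sum_{o}\big[\Tr(\eta_{o}/G_{\lambda})\big]_{0}.
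\end{equation}
If $\eta$ has nonnegative weight, then at $o^{\pm}_{l}$ we may compute with the
exact substitution $\kappa_{l}^{\pm}$. Indeed, the errors have order $z^{2N}$,
and $z$ has order $T^{3}$ on the branch. We also have
\begin{equation}\label{twins}
\eta_{o^{\pm}_{l}}\equiv\eta_{\kappa_{l}}
\quad\text{modulo weight }\ \operatorname{wt}(\eta)-n+3(M-1),
\end{equation}
up to a bounded loss. To prove the theorem we need two lemmas.

\begin{lemma}\label{good}
$\Phi_{0}$ vanishes on good pairs.
\end{lemma}

\pf Suppose first that the pair has weight $>3n$. The second term of
$\Phi_{0}$ then has positive weight. So do the terms of (\ref{branches}) at
points other than the $o^{\pm}_{l}$. The points $o^{+}_{l}$ and $o^{-}_{l}$
together contribute $T^{-N}(\eta_{o^{+}_{l}}-\eta_{o^{-}_{l}})$. This has
positive weight by (\ref{twins}).

Next let $\Xi=s\cdot\Upsilon$ and $y=\Upsilon(v)$. The forms $\Upsilon$ are
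defined on both charts. Using $\psi_{0}s=w_{2}-w_{1}$ and (\ref{taus}), we get
$$
\Phi_{0}=\Res\big((w_{2}\cdot\Upsilon)\wedge\tau_{2}
-(w_{1}\cdot\Upsilon)\wedge\tau_{1}\big)=0.
$$

Finally, let $\Xi=c\beta$ and $y=0$, where $uc=\gamma'(v)$ for some
$\gamma'\in\Omega_{B}$. Put $g=\Tr(c/u)\in P$. Apply (\ref{taus}) first to
$\gamma'$ and then to $c\,dq_{2}/(nq_{2})$. This gives
$$
0=\Res(uc\,\tau_{1}\wedge\tau_{2})
=\Res\Big(g\,\frac{dx_{1}}{ex_{1}}\wedge\frac{dq_{2}}{nq_{2}}\Big).
$$
The last residue is a nonzero multiple of $g(0)$, so $g(0)=0$. Now
$\beta\wedge\tau_{1}=-dF\wedge dG/u$. Thus (\ref{branches}) is the sum, over
the branches, of the constant terms of $g\cdot(T\,dG/dT)/G$. Each of these
series has positive order in $T$. \done

\begin{lemma}\label{linear}
Let $(y,\gamma)\in\calW$, and let $\Xi$ solve (\ref{adj}). Then
$$
\Phi_{\lambda}(\Xi,y)=\Phi_{0}(\Xi,y)+\sum_{l}\lambda_{l}E_{l}(y,\gamma).
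$$
\end{lemma}

\pf Here $\eta$ has weight at least $2n$, up to a bounded loss. So each
$\eta_{o}$ has positive weight. On the branch through $o^{-}_{l}$,
$$
1/G_{\lambda}=\big(-T^{N}+\lambda_{l}b_{l}T^{2N+i_{l}}\big)^{-1}
\equiv-T^{-N}-\lambda_{l}b_{l}T^{i_{l}}
$$
modulo positive weight. On all branches of other kinds, $1/G_{\lambda}-1/G$ has
positive weight. The claim follows from (\ref{branches}) and (\ref{twins}).
\done

\noindent {\it Proof of Theorem \ref{vanishing}:} By Proposition \ref{finite}
and Lemma \ref{good}, the functional $(y,\gamma)\mapsto\Phi_{0}(\Xi,y)$
vanishes on the common kernel of the $E_{l}$. It is therefore a linear
combination of them. By Lemma \ref{linear} we may choose $\lambda$ so that
$\Phi_{\lambda}(\Xi,y)=0$ throughout $\calW$.

By Lemma \ref{duality}, we must show that
$\Res\big((y\cdot\chi+\gamma(Z))\omega\big)=0$ for all $y$ and $\gamma$.
Wedging (\ref{chi}) with $\tau_{1}$ shows that this number is
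\begin{equation}\label{pairing}
\Res\big((y\cdot ds_{\lambda}+\gamma)\wedge dh
-(y\cdot s_{\lambda})\,\tau_{1}\wedge\mu
+(y\cdot w_{2})\,\tau_{1}\wedge\tau_{2}\big).
\end{equation}
Up to a bounded loss, $h$ has weight $\geq-N-n$. The variables $H$ and $W$ have
weight $>N+2n$, so terms involving them contribute nothing. We may therefore
replace $s_{\lambda}$ by $s$ in (\ref{pairing}), and take $y$ and $\gamma$ to
be polynomials in $X$ over $B$ and $\Omega_{B}$. Only the part of $y$ of class
1 and the part of $\gamma$ of class 2 contribute. So we may assume that
$(y,\gamma)\in\calW$.

Now use (\ref{adj}). The forms $df\wedge dh$ and $L_{v}(\Xi\wedge dh)$ are
exact, so
$$
\Res\big((y\cdot ds+\gamma)\wedge dh\big)=\Res(\Xi\wedge\mu).
$$
The form $\Xi-(y\cdot s)\tau_{1}$ is a multiple of $\theta$. By (\ref{lie}),
its product with $\mu$ is $\psi_{\lambda}\,\Xi\wedge\tau_{1}$. Hence
(\ref{pairing}) equals $\Phi_{\lambda}(\Xi,y)=0$. \done

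\section{Proof of the Main Theorem}

It remains to reglue the two charts and identify the ring that results. Fix
$\lambda$ as in Theorem \ref{vanishing}, and from now on write $s=(F,G)$ for
$s_{\lambda}$. The symbol $O(j)$ denotes an object of weight $\geq j-c$, where
$c$ depends on $B$ and $N$ but not on $a$ or $R$. Thus $h=O(0)$ and
$\chi=O(a)$. By Lemma \ref{estimates}, $L_{Z}$ carries weight $j$ to $O(j+a)$.
Since $a$ is large, Lemma \ref{duality} shows that every function which is
$O(2a)$ is a coboundary.

\begin{proposition}\label{frame}
There are an automorphism $\sigma$ of $\calO_{12}$ and pairs of 1-forms
$\alpha_{i}=s\theta+O(0)$ over $\calO_{i}$, $i=1,2$, such that
\begin{enumerate}
\item $\sigma-1-L_{Z}$ carries weight $j$ to $O(j+2a)$;
\item $\alpha_{1}=\sigma\alpha_{2}$;
\item $\alpha^{1}_{i}\wedge\alpha^{2}_{i}=(1+O(a))\,\omega$.
\end{enumerate}
\end{proposition}

\pf Write $\chi=\chi_{1}-\chi_{2}$ with $\chi_{i}=O(a)$. Begin with
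$$
\sigma=\exp(L_{Z}),\qquad \alpha_{i}=s\theta+w_{i}\tau_{i}+\chi_{i}\theta.
$$
By (\ref{theta}), $\alpha^{1}_{i}\wedge\alpha^{2}_{i}=(1+g_{i})\omega$ with
$g_{i}=O(a)$. Subtract $g_{i}w_{i}\tau_{i}$ from $\alpha_{i}$. The product then
becomes $(1+O(2a))\omega$. By (\ref{chi}), the error
$\varepsilon=\sigma\alpha_{2}-\alpha_{1}$ is $O(a)$.

Since $\sigma\omega=\omega$, comparing
$\sigma(\alpha^{1}_{2}\wedge\alpha_{2}^{2})$ with
$\alpha^{1}_{1}\wedge\alpha^{2}_{1}$ gives
$$
G\,\varepsilon^{1}(v)-F\,\varepsilon^{2}(v)=O(2a).
$$
So $\varepsilon(v)=\psi's+O(2a)$, where $\psi'=\varepsilon^{1}(v)/F=O(a)$.
Solve $(v+au)v(h')=\psi'$ with $h'=O(a)$, and define $Z'$ by
$i_{Z'}\omega=dh'$. Replace $\sigma$ by $\exp(L_{Z'})\sigma$. This satisfies
(1), and it adds $L_{Z'}(s\theta)+O(2a)$ to the error. As in (\ref{lie}), the
form $L_{Z'}(s\theta)$ takes the value $-\psi's$ on $v$. So we now have
$$
\varepsilon=O(a),\qquad \varepsilon(v)=O(2a).
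$$

Write $\varepsilon(v)=k_{1}-k_{2}$ with $k_{i}=O(2a)$ over $\calO_{i}$. Then
$\varepsilon-k_{1}\tau_{1}+k_{2}\tau_{2}$ is $O(2a)$ times $\theta$, and so it
is a coboundary too. Hence $\varepsilon=\varepsilon_{1}-\varepsilon_{2}$ with
$\varepsilon_{i}=O(a)$. Adding $\varepsilon_{i}$ to $\alpha_{i}$ changes the
error to $(\sigma-1)\varepsilon_{2}=O(2a)$. Repeat the step in this paragraph.
Each repetition raises the weight of the error by $a$ minus a fixed constant.
So the process converges, and the limit satisfies (2) and (3). \done

Define
$$
A=\{(g_{1},g_{2})\in\calO_{1}\times\calO_{2}\,|\,g_{1}=\sigma g_{2}\}.
$$
This ring is complete for the weight filtration. The leading terms of $g_{1}$
and $g_{2}$ agree, and $R_{1}\cap R_{2}=R$. Therefore
\begin{equation}\label{gr}
\gr A\subseteq B/(x_{1},x_{2})\otimes_{\C}R.
\end{equation}
By Lemma \ref{duality}(1) and successive correction, equality holds in weights
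$>a$.

\begin{proposition}\label{cover}
There is a $\C$-algebra map $\phi:B\to A$ with $\phi(b)=b+O(a)$.
\end{proposition}

\pf Let $\partial_{1},\ldots,\partial_{k}$ be a $P$-basis of $\Der(B)$. The
operator $\exp(t_{1}\partial_{1})\cdots\exp(t_{k}\partial_{k})$ is a ring map
$B\to B[[t_{1},\ldots,t_{k}]]$. Substituting elements of $\widehat{R_{i}}$ of
positive weight for the $t_{j}$ gives a ring map $\phi_{i}:B\to\calO_{i}$.

By Theorem \ref{vanishing}, $Z|_{B}=Z_{1}-Z_{2}$, where the coefficients of
$Z_{i}$ in this basis lie in $\widehat{R_{i}}$ and are $O(a)$. Use these
coefficients to define $\phi_{i}$. Then the errors
$\delta_{j}=\sigma\phi_{2}(x_{j})-\phi_{1}(x_{j})$ are $O(2a)$. The derivations
$u\,\partial/\partial x_{j}$ preserve $B$. So
$\sum\delta_{j}\,\partial/\partial x_{j}$ has coefficients $O(2a)$ in our
basis, and it is a coboundary. Add its two halves to $Z_{1}$ and $Z_{2}$. This
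raises the weight of the errors by $a$ minus a fixed constant. In the limit,
$\phi_{1}$ and $\sigma\phi_{2}$ agree on $P$.

Since $B[1/\Delta]$ is \'etale over $P[1/\Delta]$, some element
$\sum b'_{j}\otimes b''_{j}$ of $B\otimes_{P}B$ annihilates the diagonal ideal
and has $\sum b'_{j}b''_{j}$ equal to a power of $\Delta$. The element
$\sum\phi_{1}(b'_{j})\,\sigma\phi_{2}(b_{j}'')$ differs from this power by
$O(a)$, so it is a unit of $\calO_{12}$. It annihilates
$\phi_{1}(b)-\sigma\phi_{2}(b)$ for all $b$. Thus $\phi_{1}=\sigma\phi_{2}$.
\done

\noindent {\it Proof of the Main Theorem:} Regard $A$ as a $B$-algebra through
$\phi$. The leading term of $\phi(x_{j})$ is $x_{j}$. So by (\ref{gr}),
$\gr A$ is finite over $\C[x_{1},x_{2}]$, and $A$ is finite over $P$. Leading
terms also show that nonzero elements of $P$ are nonzerodivisors on each
$\calO_{i}$. In particular, $A$ has dimension two and $\phi$ is injective. The
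ring $A$ is local because $\gr_{0}A$ is local.

The rings $\calO_{i}$ are regular, so $A$ is reduced. Its total ring of
fractions is obtained by inverting the nonzero elements of $P$. An element of
that ring which is integral over $A$ lies in each normal ring $\calO_{i}$, and
hence in $A$. So $A$ is a normal domain.

By Proposition \ref{frame}, $\alpha_{i}$ is a basis of the 1-forms over
$\calO_{i}$, and the two bases correspond under $\sigma$. The dual bases
therefore define derivations $D_{1},D_{2}$ of $A$. We show that they form a
basis of $\Der(A)$.

Let $D\in\Der(A)$. Since $\gr A$ is finite over $\C[x_{1},x_{2}]$, the weight
differs from $e$ times the $(x_{1},x_{2})$-adic order by a bounded amount. So
$D$ lowers weights by a bounded amount. Choose $\tilde q_{i}\in A$ whose
leading term is a high power of $q_{i}$. It is a unit in $\calO_{i}$. Moreover
$A[1/\tilde q_{i}]$ is dense in $\calO_{i}$, because (\ref{gr}) is an equality
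in high weights. Thus $D$ extends uniquely to continuous derivations of the
$\calO_{i}$, and these are compatible with $\sigma$. Their values on
$\alpha_{1}$ and $\alpha_{2}$ glue to a vector in $A^{2}$. This vector
expresses $D$ uniquely in terms of $D_{1}$ and $D_{2}$.

So $\Der(A)\cong A^{2}$. It follows that the canonical module of the normal
surface $A$ is free, so $A$ is Gorenstein.

Finally, let $g\in A$. Wedging $dg$ with the components of $\alpha_{1}$ gives
$$
D_{1}(g)=G\,v(g)+O(a),\qquad D_{2}(g)=-F\,v(g)+O(a).
$$
Both have positive weight. Hence every derivation of $A$ takes values in the
maximal ideal. This is false for a power series ring, so $A$ is not regular.
\done

\noindent {\it Proof of the Corollary:} (1) Apply the Main Theorem to the
completed local ring $B$ of the germ. An isolated singularity such as $A$ is
the completion of a local ring of a variety \cite[Theorem 3.8]{Art2}.
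Normality, non-regularity and freeness of $\Der$ descend from the completion.
By analytic approximation \cite{Art1}, $\phi$ agrees to any given order with a
map of analytic local rings. A sufficiently close approximation is still
finite.

(2) Apply the Main Theorem to each finite extension domain of $B$ inside the
absolute integral closure. For the statement on operators we recall the
argument of \cite{Bec,Reg}. If $A$ is normal and $\Der(A)$ is free, then the
symbol of an operator of order $k$ lies in the $k$th symmetric power of
$\Der(A)$. Now use induction on $k$.

(3) Choose a normal singularity whose resolution contains the given curves,
for instance by plumbing with very negative self-intersections and
contracting. Their divisorial valuations extend to distinct divisorial
valuations of the cover in (1), with finite extensions of residue fields. The
corresponding curves have positive genus, so they appear on every resolution.
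\done

\end{document}
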